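\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{{\rm d}}
\newcommand{\Bb}{\mathcal B}
\newcommand{\Dd}{\mathcal D}
\newcommand{\Ee}{\mathcal E}
\newcommand{\Ff}{\mathcal F}
\newcommand{\Kk}{\mathcal K}
\newcommand{\Qq}{\mathcal Q}
\newcommand{\vip}{\vskip5pt}

\title{Collapses of arbitrary multiplicity for the doubly parabolic Keller-Segel equation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the explosion of the doubly parabolic Keller-Segel equation in the plane, for arbitrary relaxation time and decay rate. For each integer $k\geq 1$ and each sensitivity $\chi>8\pi k$, we show that there is a solution, issued from smooth data, in which a proportion exactly $8\pi k/\chi$ of the cells collapses on one point in finite time. When $k\geq2$, this happens through the collision of $k$ concentrating stationary profiles. No other proportion can collapse on a point. The construction is a connectedness argument. Its main ingredient is that the explosion time is continuous in the initial condition as soon as one of the collapses is simple.
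\end{abstract}

\section{Introduction}

\paragraph{Motivation.}
Cells that secrete a chemical and climb its gradient tend to aggregate. In the planar Keller-Segel model~\cite{KS}, aggregation may end in a \emph{collapse}: a positive fraction of the population reaches a single point in finite time. Fournier and Toma\v sevi\'c~\cite{FT1,FT2} derive the doubly parabolic version of this model from particle systems when the sensitivity is small. They point out in~\cite{FT2} how little is known about its explosion for larger sensitivities. The aim of this article is to determine which fractions of the population can collapse.

\paragraph{The Keller-Segel equation.}
The cell density $\rho_t$, a probability density on $\R^2$, and the chemoattractant concentration $c_t$ solve
\begin{equation}\label{KS0}
\partial_t\rho=\Delta\rho-\chi\nabla\cdot(\rho\nabla c),\qquad \theta\partial_tc=\Delta c-\lambda c+\rho .
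\end{equation}
Here $\chi>0$ is the sensitivity, $\theta$ the relaxation time and $\lambda\geq0$ the decay rate. Solutions are global when $\chi<8\pi$, see Calvez-Corrias~\cite{CC}. When $\lambda=0$, the equation for $\chi\rho$ has a family of stationary solutions of mass $8\pi$, called \emph{bubbles}. A collapse has \emph{multiplicity} $k$ if it involves a proportion $8\pi k/\chi$ of the cells. It is \emph{simple} if $k=1$.

\paragraph{Explosion in the parabolic-elliptic case.}
When $\theta=0$, there are finitely many blow-up points and each has an integer multiplicity, see Suzuki~\cite{Su} and Chen-Li-Wang~\cite{CLW}. Solutions with several simple collapses are built by Buseghin-D\'avila-del Pino-Musso~\cite{BDPM}. Whether a multiplicity larger than $1$ can occur remained open for a long time. After a formal study by Seki-Sugiyama-Vel\'azquez~\cite{SSV}, a collapse of multiplicity $2$ was constructed by Collot-Ghoul-Masmoudi-Nguyen~\cite{CGMN}, through a delicate spectral and modulation analysis. We know of no construction with $k\geq3$.

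\paragraph{Explosion in the doubly parabolic case.}
When $\theta>0$, the second moment no longer satisfies a closed equation, and much less is known. Radial simple collapses were constructed by Herrero-Vel\'azquez~\cite{HV} and Schweyer~\cite{Sc}. Mizoguchi gave a criterion for the explosion of radial solutions~\cite{Mi1} and showed that explosion is always of type II~\cite{Mi2}. Without symmetry and in bounded domains, Horstmann-Wang~\cite{HW} found solutions that blow up in finite or infinite time. In the same setting, Nagai-Senba-Suzuki~\cite{NSS} proved that a Dirac mass forms at each \emph{isolated} blow-up point, and it is shown in~\cite{Res} that some mass stays outside the blow-up set. To our knowledge, no multiple collapse has been exhibited.

\paragraph{Main result (informal).}
Fix any $\theta>0$, $\lambda\geq0$ and $\chi>0$. A proportion $p>0$ of the cells collapses on one point, for some solution to~\eqref{KS0}, if and only if
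$$
p=\frac{8\pi k}{\chi}\quad\hbox{for some integer $k\geq1$ such that $8\pi k<\chi$.}
$$
The main point is the existence part for $k\geq2$. The collapse we obtain is a collision of $k$ bubbles placed at the vertices of a shrinking regular polygon.

\paragraph{Strategy.}
We consider data made of $k$ very concentrated bumps on a regular polygon of radius $\sigma\in[0,1]$, each of mass slightly above $8\pi$. All these solutions explode quickly. When $\sigma=1$ the bumps collapse separately, and when $\sigma=0$ the collapse is at the origin. By symmetry and quantization of the mass, there are only three outcomes: $k$ simple collapses, one simple collapse at the origin, or one collapse of multiplicity $k$. We show that the first two are stable, so that the third must occur.

\vip
Stability is the heart of the matter. A simple collapse has exactly the critical mass, so a nearby solution could a priori concentrate and then spread out again. We exclude this by linearizing around the Dirac mass at well-chosen scales. The memory of the chemoattractant produces an additional term, which turns out to be the time derivative of a negligible quantity.

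\paragraph{Discussion.}
The construction gives no rate of concentration, and the bubbles are described along a sequence of times only. We use $\theta>0$ throughout and claim nothing for $\theta=0$. Along the way, we obtain a criterion for explosion in finite time that needs no symmetry, see Proposition~\ref{expl}.

\vip
Several ideas come from earlier work. Deducing explosion from an inequality between the free energy and its dissipation follows Winkler~\cite{W2} and Mizoguchi~\cite{Mi1}. Integrals of a power of $\rho$ with a weight depending on $c$ are a common tool, see e.g.~\cite{W1}. The vanishing of the residual mass in parabolic variables is Suzuki's idea~\cite{Su}, and the bubble decomposition follows Brezis-Merle~\cite{BM} and Li-Shafrir~\cite{LS}. The Schwarzian derivative is classical for Liouville's equation. The linearization around a Dirac mass also underlies~\cite{HV,CGMN}.

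\paragraph{Plan of the paper.}
The results are stated in Section~\ref{smain}, and Section~\ref{spre} collects some tools. In Section~\ref{sexp}, we bound the remaining lifetime of a solution in terms of its free energy. Quantization is proved in Section~\ref{squ} and stability in Section~\ref{sst}. Multiple collapses are constructed in Section~\ref{smu}. Two technical lemmas are postponed to Appendix~\ref{app}.

\section{Main results}\label{smain}

\paragraph{Solutions.}
We fix $\theta>0$, $\lambda\geq0$ and $\chi>0$. With $u=\chi\rho$ and $v=\chi c$, equation~\eqref{KS0} becomes
\begin{equation}\label{KS}
\partial_tu=\Delta u-\nabla\cdot(u\nabla v),\qquad\theta\partial_tv=\Delta v-\lambda v+u,\qquad \int u_t=\chi .
\end{equation}
A subscript $t$ always denotes the value at time $t$. A \emph{datum} is a pair $(u_0,v_0)$ of nonnegative functions such that $\int u_0=\chi$ and such that the norm
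$$
\|(1+|x|^2)u_0\|_{1}+\|u_0\|_\infty+\|v_0\|_{H^1}+\|v_0\|_{W^{1,\infty}}
$$
is finite. We use the standard local theory. Each datum generates a unique maximal solution on an interval $[0,T)$, which is smooth and positive for $t>0$. If $T<\infty$, then $u$ is unbounded as $t\uparrow T$. For $t<T$, the solution on $[0,t]$ depends continuously on the datum. In particular, $T$ is lower semicontinuous.

\vip
When $T<\infty$, we denote by $\Bb$ the set of points $x$ such that $u$ is unbounded in every neighborhood of $(T,x)$.

\paragraph{Bubbles.}
For $\ell>0$ and $z\in\R^2\simeq\mathbb C$, we set
$$
U_{\ell,z}(x)=\frac{8\ell^2}{(\ell^2+|x-z|^2)^2},\qquad V_{\ell,z}(x)=-2\log(\ell^2+|x-z|^2).
$$
Thus $-\Delta V_{\ell,z}=U_{\ell,z}=8\ell^2e^{V_{\ell,z}}$ and $\int U_{\ell,z}=8\pi$. Given times $s_n\uparrow T$, a sequence $(\ell_n,z_n)$ is \emph{a bubble of} $(u_{s_n})$ if $\ell_n\to0$ and $\ell_n^2u_{s_n}(z_n+\ell_n\cdot)\to U_{1,0}$ locally uniformly. Two bubbles are \emph{separated} if $|z_n-z_n'|/(\ell_n+\ell_n')\to\infty$.

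\paragraph{Main result.}

\begin{theorem}\label{main}
Let $k\geq1$ be an integer and assume that $\chi>8\pi k$. There is a smooth datum for which $T<\infty$, $\Bb=\{0\}$ and, weakly as $t\uparrow T$,
$$
u_t\to8\pi k\,\delta_0+u_T,\qquad\hbox{with } u_T\in L^1(\R^2).
$$
If $k\geq2$, there are moreover $s_n\uparrow T$, $z_n\to0$ and $\ell_n=o(|z_n|)$ such that
$$
\Big\|u_{s_n}-u_T-\sum_{j=1}^kU_{\ell_n,\,z_ne^{2i\pi j/k}}\Big\|_{1}\to0 .
$$
\end{theorem}

The proof relies on the next two results. The first one also shows that Theorem~\ref{main} exhausts all the possible collapse masses.

\begin{theorem}\label{quant}
Assume that $T<\infty$. Then $\Bb$ is finite and nonempty and, weakly as $t\uparrow T$,
$$
u_t\to\mu_T=\sum_{x\in\Bb}8\pi k_x\delta_x+u_T .
$$
Here the $k_x$ are positive integers, $u_T\in L^1(\R^2)$ is a.e. positive, and $u_t\to u_T$ locally uniformly outside $\Bb$. For each $x\in\Bb$, there are $s_n\uparrow T$ and $k_x$ pairwise separated bubbles of $(u_{s_n})$ whose centers tend to $x$.
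\end{theorem}

\begin{theorem}\label{stab}
Consider a datum for which $T<\infty$ and $k_x=1$ for at least one $x\in\Bb$. Then $T$ and $\mu_T$ (for the weak topology) are continuous functions of the datum at this point.
\end{theorem}

\section{Preliminaries}\label{spre}

\paragraph{Notation.}
We write $B_r(x)$ for balls, $B_r=B_r(0)$ and $\Qq_r(t,x)=[t-r^2,t]\times B_r(x)$. We fix a smooth radial function $\zeta$ with ${\bf 1}_{B_1}\leq\zeta\leq{\bf 1}_{B_2}$. We set $\Gamma(x)=-\frac1{2\pi}\log|x|$ and
$$
[f]=\sup_{x\in\R^2,\,r>0}\ \frac1r\int_{B_r(x)}|f|\leq\sqrt\pi\|f\|_2 .
$$
Constants may always depend on $\theta,\lambda,\chi$. Except in Section~\ref{sexp}, they may also depend on upper bounds for the time horizon and for the norm of the datum.

\paragraph{The free energy.}
With $h=\log u-v$ and $g=\theta\partial_tv+\lambda v$, equation~\eqref{KS} reads
$$
\partial_tu=\nabla\cdot(u\nabla h),\qquad-\Delta v=u-g .
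$$
We introduce
$$
F(t)=\int\Big(u\log u-uv+\frac12|\nabla v|^2+\frac\lambda2v^2\Big),\qquad D_\Omega(t)=\int_\Omega\big(u|\nabla h|^2+\theta|\partial_tv|^2\big),
$$
as well as $D=D_{\R^2}$ and $M_2(t)=\int|x|^2u_t$. It is classical that $F'=-D$. By the Cauchy-Schwarz inequality, for $s<t$,
\begin{gather}
\Big|\int\varphi\,(u_t-u_s)\Big|\leq\sqrt\chi\,\|\nabla\varphi\|_\infty\int_s^t\sqrt{D_{{\rm supp}\,\varphi}},\label{mass}\\
M_2(t)\leq2M_2(s)+2(t-s)(F(s)-F(t)).\label{m2}
\end{gather}

\paragraph{Bounds on the chemoattractant.}
Let $\Kk_s(x)=(4\pi s)^{-1}e^{-\theta|x|^2/(4s)}$. We have $|\nabla^j\Kk_s(x)|\leq C(s+|x|^2)^{-1-j/2}$ and $\int_0^\infty\nabla\Kk_s\dd s=\nabla\Gamma$. Since
$\int_{B_r(x)}|\nabla\Kk_s*u|\leq C\min\{s^{-1/2},r^2s^{-3/2}\}$, Duhamel's formula gives, on bounded time intervals,
\begin{equation}\label{vb}
\|v_t\|_2+[\nabla v_t]\leq C(1+\|v_0\|_2+[\nabla v_0]).
\end{equation}
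By the Poincar\'e and John-Nirenberg inequalities, there are $\alpha\in(0,\frac12]$ and $C$, depending only on the right-hand side of~\eqref{vb}, such that
\begin{equation}\label{JN}
\frac1{|B|}\int_Be^{\alpha|v_t-v_B|}\leq C\quad\hbox{for every ball $B$, where $v_B$ is the mean of $v_t$ on $B$.}
\end{equation}
Duhamel's formula also gives $\|v_t\|_4\leq C$. Treating $\lambda v$ as a source term, we deduce that
\begin{equation}\label{duh}
\Big\|\nabla v_t-\int_0^t\nabla\Kk_s*u_{t-s}\,\dd s\Big\|_\infty\leq C .
\end{equation}

\paragraph{Zooms.}
The \emph{zoom} at $(t,x)$ with factor $r\leq1$ is the pair
$$
(s,y)\mapsto\big(r^2u_{t+r^2s}(x+ry),\ v_{t+r^2s}(x+ry)\big).
$$
It solves~\eqref{KS} with $\lambda r^2$ in place of $\lambda$. Masses, $[\nabla v]$ and time integrals of $D$ are unchanged. The term $\lambda r^2v$ has norm at most $Cr$ in $L^2$ and $Cr^{3/2}$ in $L^4$.

\begin{lemma}\label{reg}
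There is $m_0\in(0,1)$ with the following property. Let $t<T$ and $r\leq\min\{1,\sqrt t\}$, and assume that $m:=\sup_{s\in[t-r^2,t]}\int_{B_r(x)}u_s\leq m_0$. Then $r^2u\leq Cm$ and $r|\nabla v|\leq C$ on $\Qq_{r/4}(t,x)$. Moreover, in the zoom at $(t,x)$ with factor $r$, both $u$ and $\nabla v$ are bounded in a H\"older norm on $\Qq_{1/8}(0,0)$.
\end{lemma}

\begin{proof}
If $u\leq N\sigma^{-2}$ on $\Qq_\sigma(s,y)$, then $|\nabla v_s(y)|\leq C(1+N)/\sigma$. This follows from~\eqref{duh}, using only the total mass outside the cylinder.

Let $d(s,y)=\max\{|y-x|,\sqrt{t-s}\}$ and let $(s_0,y_0)$ maximize $(r-d)^2u$ on $\Qq_r(t,x)$. Put $\sigma=u_{s_0}(y_0)^{-1/2}$ and assume that the maximum exceeds $16$. Then $u\leq4\sigma^{-2}$ on $\Qq_{2\sigma}(s_0,y_0)\subset\Qq_r(t,x)$, so that $|\nabla v|\leq C/\sigma$ on $\Qq_\sigma(s_0,y_0)$. The local boundedness estimate for equations with bounded drift~\cite{AS} gives
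$$
\sigma^{-2}\leq C\sigma^{-4}\iint_{\Qq_\sigma(s_0,y_0)}u\leq Cm_0\sigma^{-2},
$$
which is absurd if $m_0$ is small. Hence $u\leq Cr^{-2}$ on $\Qq_{3r/4}(t,x)$ and $|\nabla v|\leq C/r$ on $\Qq_{r/2}(t,x)$. The other claims follow from the local estimates of~\cite{AS}, applied to $u$ and to $\nabla v$.
\end{proof}

\begin{lemma}\label{lim}
Consider a sequence of zooms $(u^n,v^n)$ of solutions with bounded data, at times lying in a compact subset of $(0,\infty)$. Assume that $u^n_0\to\mu$ vaguely, and set $d^n_K=\sup_{\sigma\in(0,1]}\sigma^{-1}\int_{-\sigma}^0D^n_{B_K}$.

(i) If $(d^n_K)_n$ is bounded for each $K$, then every atom of $\mu$ has mass at least $m_0$. Away from the atoms, $u^n_0$ and $\nabla v^n_0$ are relatively compact for local uniform convergence.

(ii) Assume that the factors tend to $0$ and that $d^n_K\to0$ for each $K$. Then $\nabla v^n_0\to\nabla\Gamma*\mu$ locally uniformly away from the atoms. If $\mu$ has no atom, it is $0$ or some $U_{\ell,z}$. If $\mu$ has an atom of mass at least $4\pi$, it is purely atomic.
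\end{lemma}

\begin{proof}
If $\mu(\{y\})<m_0$, then~\eqref{mass} shows that Lemma~\ref{reg} applies on a small fixed cylinder with top $(0,y)$. This proves (i).

In case (ii), $g^n_0\to0$ in $L^2_{loc}$. Any weak limit $W$ of $\nabla v^n_0$ is thus curl-free, with $-\nabla\cdot W=\mu$ and $[W]<\infty$. The harmonic field $W-\nabla\Gamma*\mu$ vanishes by the mean value property. So $W=\nabla V$, where $V(x)=\frac1{2\pi}\int\log\frac{1+|y|}{|x-y|}\mu(\dd y)$.

Next, $\nabla u^n_0-u^n_0\nabla v^n_0\to0$ in $L^1_{loc}$. Hence $\mu=\gamma e^V$ on the complement of the atoms, which is connected, for some constant $\gamma\geq0$. Near an atom of mass at least $4\pi$, $e^V$ is not integrable, which forces $\gamma=0$. If there is no atom and $\gamma>0$, then $U=\gamma e^V$ solves $-\Delta\log U=U$ in $\R^2$ and is integrable. By the theorem of Chen-Li~\cite{CL}, it is some $U_{\ell,z}$.
\end{proof}

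\paragraph{The Schwarzian derivative.}
Let $\partial=\frac12(\partial_1-i\partial_2)$, so that $\Delta=4\partial\bar\partial$. At a fixed time, set $S=\partial^2v-\frac12(\partial v)^2$ and $\psi=e^{-v/2}$. A direct computation gives
\begin{equation}\label{schw}
4\bar\partial S=\partial g-g\,\partial v-u\,\partial h,\qquad\partial^2\psi=-\tfrac12S\psi .
\end{equation}
Thus $S$ is small when the dissipation is small. By Lemma~\ref{cplx}, $\psi$ is then close to an element of
$$
\mathcal P=\{x\mapsto p_0+2p_1\cdot x+p_2|x|^2\ :\ p_0,p_2\in\R,\ p_1\in\R^2\}.
$$

\section{From low free energy to explosion}\label{sexp}

For $A,b\geq1$, we consider the condition
\begin{equation}\label{H}
u_0(x)\geq A^{-1}e^{-b|x|^2}\quad\hbox{and}\quad\|v_0\|_2+[\nabla v_0]\leq A .
\end{equation}
In this section, unless otherwise stated, constants depend on the datum only through $A$ and $b$. Our goal is the following result.

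\begin{proposition}\label{expl}
There are $\tau\in(0,1]$, depending on $b$ but not on $A$, and $\delta_0>0$, such that the following holds under~\eqref{H}. If $0\leq t_1<T'\leq\min\{T,\tau,t_1+\delta_0\}$, then for all $t\in[t_1,T')$,
$$
T'-t\leq Ce^{\delta_0F(t)}\qquad\hbox{and}\qquad\int_t^{T'}\sqrt D\leq C(T'-t)^{1/4}.
$$
The constant $C$ also depends on upper bounds for $M_2(t_1)$ and $F(t_1)$.
\end{proposition}

We first show that $u$ cannot become too small, however concentrated it is elsewhere.

\begin{lemma}\label{neg}
There is $\tau\in(0,1]$, depending on $b$ but not on $A$, such that the following holds under~\eqref{H}.

(i) There are $\beta\in(0,1)$ and $b_1\geq1$ such that $\int(u_t^{-1}e^{-b_1|x|^2})^\beta\leq C$ for all $t<T\wedge\tau$.

(ii) For $q\geq1$, there are $\delta_q>0$ and $C_q$ with the following property. If $I=[t,t+\delta]\subset[0,T\wedge\tau)$, $\delta\leq\delta_q$ and $\int_ID\leq1$, then for all $R\geq1$,
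$$
\|u^{-q}_{t+\delta}\|^2_{L^2(B_R)}+\int_{t+\delta/2}^{t+\delta}\|u_s^{-q}\|^2_{H^1(B_R)}\dd s\leq e^{C_qR^2}\delta^{-C_q}.
$$
\end{lemma}

\begin{proof}
The computations below use only the linear equation satisfied by $u$ and the signs in the equation for $v$. To justify them, replace $u$ by the solution of this linear equation issued from $u_0+\eta$. It is larger than $u$, and is bounded above and away from $0$ on compact time intervals. Then let $\eta\to0$ and use Fatou's lemma.

\vip
{\it Step 1.} Let $w=\log u$, so that $\partial_tw=\Delta h+\nabla w\cdot\nabla h$. Put $n(t)=e^{\lambda t/\theta}$ and take $\tau$ so small that $n\leq2$. Then $\partial_t(nv)\geq\frac n\theta\Delta v$. For $p\in(0,1]$, define
$$
f=e^{-pw-nv-\Phi},\qquad\Phi=(b+1)(1+t/\tau)|x|^2,\qquad Z=p\nabla w+n\nabla v+\nabla\Phi .
$$
Integrating by parts,
$$
\frac{\dd}{\dd t}\int f\leq\int f\Big[-p(Z+\nabla w)\cdot(\nabla w-\nabla v)-\frac n\theta Z\cdot\nabla v-\partial_t\Phi\Big].
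$$
With $C$ depending only on $\theta$, the bracket is at most
$$
-p|\nabla w|^2-\frac1\theta|\nabla v|^2+Cp\big(|\nabla w||\nabla v|+|\nabla v|^2\big)+C|\nabla\Phi|\big(p|\nabla w|+|\nabla v|\big)-\partial_t\Phi .
$$
If $p$ is small, this is at most $C|\nabla\Phi|^2-\partial_t\Phi$, which is nonpositive if $\tau b$ is small. Since $v\geq0$, we obtain
$\int u_t^{-p}e^{-2v_t-2(b+1)|x|^2}\leq C$. By~\eqref{vb} and~\eqref{JN}, $\int e^{\alpha v_t-|x|^2}\leq C$. H\"older's inequality gives (i).

\vip
{\it Step 2.} The function $y=u^{-q}$ satisfies $\partial_ty\leq\Delta y-\nabla v\cdot\nabla y+qy\Delta v$. For $s\in I$, we now set
$$
f=ye^{-\Phi},\qquad\Phi=qb_1\big(1+(s-t)/\delta_q\big)|x|^2,\qquad J=\|f\|_2^2,\qquad H=\|\nabla f\|_2^2 .
$$
Then
$$
\frac12J'\leq-H+\int f^2(|\nabla\Phi|^2-\partial_t\Phi)+\Big(q+\frac12\Big)\int f^2\Delta v-\int f^2\nabla v\cdot\nabla\Phi .
$$
Since $\Delta v\leq g$ and $\|f\|_4^4\leq CJH$, the third term is at most $\frac14H+C_q(1+D)J$. For the last one we use the inequality $\int|\phi||\nabla v|\leq C[\nabla v]\int|\nabla\phi|$ of Meyers-Ziemer~\cite{MZ}, with $\phi=|x|f^2$. This bounds it by $\frac14H+C_q\int(1+|x|^2)f^2$. Hence, if $\delta_q$ is small,
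$$
J'\leq-H+C_q(1+D)J .
$$
By (i), $\int f^{\beta/q}\leq C$. Interpolating with $\|f\|_4^4\leq CJH$, we find $H\geq cJ^{1+\gamma}$ for some $\gamma>0$. Since $\int_ID\leq1$, it follows that $J(s)\leq C_q(s-t)^{-1/\gamma}$, and then that $\int_{t+\delta/2}^{t+\delta}H\leq C_q\delta^{-1/\gamma}$.
\end{proof}

We next show that very small balls carry hardly more than the critical mass. We write $E(t)=\|\nabla v_t\|_2^2$.

\begin{lemma}\label{crit}
Assume~\eqref{H}. Let $0<t<T\wedge1$ and let $r>0$ satisfy $\eta:=r\sqrt{(1+D(t))(1+E(t))}\leq1$. Then $\int_{B_r(x)}u_t\leq8\pi+C\eta^{2\alpha}$ for all $x\in\R^2$.
\end{lemma}

\begin{proof}
We zoom so that the ball is $B_1$, and we subtract from $v$ its mean on $B_5$. Then $\|g\|_2\leq C\eta$. By~\eqref{schw} and Lemma~\ref{cplx}-(i), $\|S\|_{L^1(B_4)}\leq C\eta$. Since $\Delta v\leq g$, the mean value inequality and~\eqref{JN} give $v\geq-C$ on $B_4$. So $\psi\leq C$ there. By Lemma~\ref{cplx}-(ii), there is $P\in\mathcal P$ such that $\psi\leq P\leq\psi+C\eta$ on $B_2$. Consequently,
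$$
0\leq\log P-\log\psi\leq\log(1+C\eta e^{v/2})\leq C\eta^{2\alpha}e^{\alpha v}\quad\hbox{on $B_2$.}
$$
Using~\eqref{JN} again,
$$
\int\zeta u=\int\zeta g+2\int\log\psi\,\Delta\zeta\leq C\eta^{2\alpha}+2\int\zeta\,\Delta\log P .
$$
But $\Delta\log P=4(p_0p_2-|p_1|^2)/P^2$. If $p_0p_2\leq|p_1|^2$, this is nonpositive. Otherwise $2\Delta\log P$ is some $U_{\ell,z}$, which has mass $8\pi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{expl}]
{\it Step 1.} Fix $t\in(0,T\wedge\tau)$ such that $F(t)\leq0$. Put $R=3+\sqrt{M_2}$ and $N=2+D+\|u^{-1}\|_{H^1(B_R)}$. We show that
\begin{equation}\label{loj}
-F\leq C(M_2+\log N).
\end{equation}
Let $\ell$ be the largest number in $(0,1]$ such that every ball of radius $\ell$ has mass at most $6\pi$, and let $\Lambda=|\log\ell|$. Since $F\leq0$, Lemma~\ref{hls} gives $E\leq C(1+M_2+\Lambda)$.

Assume that $\ell\leq\frac12$. Some ball $B_\ell(x_0)$ has mass $6\pi$, and then $B_1(x_0)\subset B_R$. We denote by $\bar f(r)$ the mean of a function $f$ on the circle $\partial B_r(x_0)$. For $r\in[\ell,1]$,
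$$
-r\bar v'(r)=\frac1{2\pi}\int_{B_r(x_0)}(u-g)\geq3-CrN,\qquad\overline{u^{-1}}(r)\leq CN(1+|\log r|)^{1/2}.
$$
The second bound holds because $\|u^{-1}\|_{H^1(B_1(x_0))}\leq N$. Choose $r_1\in[\ell,2\ell]$ such that $\bar u(r_1)\leq C\ell^{-2}$. By Jensen's inequality, $\overline{\log u}(r_1)\leq2\Lambda+C$ and $\overline{\log u}(1)\geq-\log(CN)$. Hence $\bar h(1)-\bar h(r_1)\geq\Lambda-CN$. On the other hand,
$$
\bar h(1)-\bar h(r_1)\leq\sqrt D\,\Big(\int_{r_1<|x-x_0|<1}\frac{\dd x}{u\,|x-x_0|^2}\Big)^{1/2}\leq CN(1+\Lambda)^{3/4}.
$$
Thus $\Lambda\leq CN^4$, which is also true if $\ell>\frac12$. So $E\leq C(N^4+M_2)$.

By Lemma~\ref{crit}, there is now $r\leq1$, with $|\log r|\leq C\log(N+M_2)$, such that every ball of radius $r$ has mass at most $8\pi+(1+E)^{-1}$. A second application of Lemma~\ref{hls} gives~\eqref{loj}.

\vip
{\it Step 2.} Take $\delta_0\leq\delta_1$ and let $I=[t,t+\delta]\subset[t_1,T')$ satisfy $\int_ID\leq1$. Assume that $F(t)\leq0$. By Lemma~\ref{neg}-(ii) with $q=1$, there is $s\in I$ such that $\log N(s)\leq C(1+\sup_IM_2+|\log\delta|)$. As $F$ is nonincreasing, \eqref{loj} yields
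$$
-F(t)\leq C_1\big(1+\sup_IM_2+|\log\delta|\big),
$$
where $C_1$ depends only on $A,b$. By~\eqref{m2}, $\sup_IM_2\leq C-2\delta_0F(t)$. Choosing $\delta_0\leq1/(4C_1)$, we get $\delta\leq Ce^{\delta_0F(t)}$. This bound is obvious if $F(t)>0$.

Now cut $[t,T')$ into consecutive intervals on each of which $F$ decreases by $1$, or by less for the last one. The $j$-th interval has length at most $\min\{T'-t,Ce^{\delta_0(F(t)-j)}\}$. The integral of $\sqrt D$ over it is at most the square root of its length. Both claims follow by summing over $j$.
\end{proof}

\begin{corollary}\label{cor}
Consider any datum for which $T<\infty$. There are $t_1<T$, $\delta>0$ and $C$ such that the following holds for every datum close enough to it, with maximal time $\tilde T$. If $t_1\leq t<T'\leq\min\{\tilde T,T+\delta\}$, then
$$
-F(t)\leq C+C|\log(T'-t)|\qquad\hbox{and}\qquad\int_t^{T'}\sqrt D\leq C(T'-t)^{1/4}.
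$$
Moreover, Lemma~\ref{neg} applies to the given solution on $[t_1,T)$.
\end{corollary}

\begin{proof}
Let $t_0\in[T/2,T)$. On $[0,t_0]$, $u/\chi$ is the density of a diffusion with bounded drift. By Girsanov's theorem and the Cauchy-Schwarz inequality, the probability that it lies in $B_1(x)$ at time $t_0/2$ is at least a constant times the square of the same probability without drift. Aronson's lower bound~\cite{Ar} on $[t_0/2,t_0]$ then gives $u_{t_0}(x)\geq c\,e^{-b|x|^2}$. Here $c$ depends on $t_0$, but $b$ depends only on $T$.

We may therefore choose $t_0$ with $T-t_0<\tau/2$. The pair $(u_{t_0},v_{t_0})$ satisfies~\eqref{H} for some $A$, uniformly for nearby data. We apply Proposition~\ref{expl} to the solutions restarted at $t_0$, with $t_1=\max\{t_0,T-\delta_0/2\}$ and $\delta=\frac12\min\{\tau,\delta_0\}$.
\end{proof}

\section{Quantization of the collapses}\label{squ}

\begin{proof}[Proof of Theorem~\ref{quant}]
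{\it Step 1.} By Corollary~\ref{cor} and~\eqref{mass}, $u_t$ converges to some measure $\mu_T$ in the Wasserstein distance $W_1$. If $\mu_T(\{x\})<m_0$, Lemma~\ref{reg} shows that $u$ is bounded and H\"older continuous near $(T,x)$. By tightness, the same holds uniformly for $|x|$ large. Hence $\Bb$ is the set of atoms of $\mu_T$, it is finite and nonempty, and the rest of $\mu_T$ has a density $u_T$. Lemma~\ref{neg}-(i) and Fatou's lemma show that $u_T>0$ a.e.

From now on, we fix $x_0\in\Bb$ and set $m_*=\mu_T(\{x_0\})$.

\vip
{\it Step 2.} Here we select some times. Let $\Xi(t)=\int_t^T(\frac{T-s}{T-t})^{1/2}D(s)\dd s$. By Corollary~\ref{cor}, $\int_0^{T-\eta}D\leq C|\log\eta|$ for small $\eta$. By Fubini's theorem and a dyadic decomposition of $[T-\eta,T)$,
$$
\int_{t_1}^{T-\eta}\frac{\Xi(t)}{T-t}\dd t\leq2\int_{t_1}^TD(s)\min\Big\{1,\sqrt{\frac{T-s}\eta}\Big\}\dd s\leq C|\log\eta| .
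$$
So there are $r_n\to0$ such that $\Xi(T-r_n^2)\leq C$. Let $u^n$ be the zoom at $(T,x_0)$ with factor $r_n$, extended to time $0$ by means of $\mu_T$. By~\eqref{mass} and the Cauchy-Schwarz inequality,
\begin{equation}\label{equi}
\Big|\int\varphi\,(u^n_s-u^n_{s'})\Big|\leq C\|\nabla\varphi\|_\infty|s-s'|^{1/4}\qquad\hbox{for } s,s'\in[-1,0].
\end{equation}
Since $\int_{T-r_n^2}^{T-r_n^2/4}D\leq C$, the weak maximal inequality provides $s_n\in[T-r_n^2/2,T-r_n^2/4]$ such that
\begin{equation}\label{sn}
\frac1\sigma\int_{s_n-\sigma}^{s_n}D\leq\frac C{r_n^2}\qquad\hbox{for all }\sigma\in(0,r_n^2/4].
\end{equation}

{\it Step 3.} By~\eqref{equi}, along a subsequence, $u^n_s\to\nu_s$ vaguely, uniformly in $s\in[-1,0]$, and $\nu_0=m_*\delta_0$. Testing with $\zeta(\cdot/R)$, we see that $\nu_s(\R^2)=m_*$ and that $\nu_s(B_{2R}^c)\leq C/R$. We claim that $\nu_s$ is purely atomic for all $s\in(-1,0)$.

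Let $\Sigma_s$ be the finite set of atoms of $\nu_s$ of mass at least $m_0$. If $y\notin\Sigma_s$, then by~\eqref{equi} and Lemma~\ref{reg}, on some cylinder with top $(s,y)$, $\nu$ is a continuous nonnegative solution of a Fokker-Planck equation with bounded drift. If it vanishes at $(s,y)$, it vanishes on a smaller such cylinder, by Harnack's inequality~\cite{AS}.

For $|y_0|$ large, this applies all along $(-1,0]\times\{y_0\}$. As $\nu$ vanishes at $(0,y_0)$, it vanishes on this whole segment. For fixed $s$, the zero set of $\nu_s$ is thus nonempty, open and closed in the connected set $\R^2\setminus\Sigma_s$. The claim follows.

\vip
{\it Step 4.} A \emph{frame} is a sequence $(\ell_n,x_n)$ with $\ell_n\leq r_n/2$ such that $\ell_n^2u_{s_n}(x_n+\ell_n\cdot)$ converges vaguely. We extract subsequences freely. By~\eqref{sn}, Lemma~\ref{lim}-(i) applies in each frame, and Lemma~\ref{lim}-(ii) applies if $\ell_n=o(r_n)$. We prove the following statement.

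\vip
\noindent $(*)$ If the limit $\mu$ in a frame has an atom of mass $m$ at $y$, then $m=8\pi k$ for some integer $k\geq1$, and there are $k$ pairwise separated bubbles of $(u_{s_n})$ with widths $o(\ell_n)$ and centers $x_n+\ell_n(y+o(1))$.

\vip
Applied to the frame $(r_n/2,x_0)$ and combined with Step 3, this will complete the proof. Put $\eta=m_0/2$. Since every atom has mass at least $2\eta$, we may assume by induction that $(*)$ holds for all atoms of mass at most $m-\eta$. We may also assume that $y=0$.

Fix $\varsigma>0$ such that $\mu(B_{4\varsigma}\setminus\{0\})<\eta/2$. Let $B_{\ell'_n}(x'_n)$ have minimal radius among the balls centered in $\overline{B_{\varsigma\ell_n}(x_n)}$ that carry a mass $m-\eta$. Then $\ell'_n+|x'_n-x_n|=o(\ell_n)$. The limit $\mu'$ in the frame $(\ell'_n,x'_n)$ has total mass $m'\in[m-\eta,m]$. By minimality, its atoms have mass at most $m-\eta$, so they satisfy $(*)$. By Lemma~\ref{lim}-(ii), $\mu'$ is either some $U_{\ell,z}$ or a finite sum of such atoms. In both cases $m'=8\pi k$ with $k\geq1$, and we have $k$ separated bubbles. It remains to show that $m'=m$.

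We take $x'_n$ as the origin. There are $R_0,\varsigma_0>0$ such that, for $n$ large,
\begin{equation}\label{neck}
x\cdot\nabla v_{s_n}(x)\leq-3\qquad\hbox{if } R_0\ell'_n\leq|x|\leq\varsigma_0\ell_n .
\end{equation}
Otherwise, \eqref{neck} fails at some points $y_n$ with $\ell'_n\ll|y_n|\ll\ell_n$. The limit in the frame $(|y_n|,0)$ has total mass at most $m$, and an atom at $0$ of mass $m''\geq m'\geq m-\eta$. It thus has no other atom, and equals $m''\delta_0$ by Lemma~\ref{lim}-(ii). Then $y_n\cdot\nabla v_{s_n}(y_n)\to-m''/(2\pi)\leq-4$, a contradiction.

For $R>R_0$ and $r<\varsigma_0/2$, let $\varphi(x)=\zeta(x/(r\ell_n))-\zeta(x/(R\ell'_n))$. Since $\int\nabla\cdot(x\varphi u)=0$, \eqref{neck} gives, at time $s_n$,
$$
\int\varphi u\leq-\int\varphi u\,(2+x\cdot\nabla v)=\int u\,x\cdot\nabla\varphi+\int\varphi u\,x\cdot\nabla h .
$$
The last term is at most $Cr$ by~\eqref{sn}. Letting $n\to\infty$, we get
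$$
m-m'\leq C\mu'(B_R^c)+C\mu(\overline{B_{2r}}\setminus\{0\})+Cr .
$$
We conclude by letting $R\to\infty$ and $r\to0$.
\end{proof}

\section{Stability of simple collapses}\label{sst}

We prove Theorem~\ref{stab}. Consider a sequence of data converging to the given one, with solutions $(u^n,v^n)$ and maximal times $T_n$. If $T_n\to T$, then Corollary~\ref{cor} and~\eqref{mass} show that the final measures converge. Since $\liminf T_n\geq T$, it suffices to exclude that $T_n>T+2\delta$ along a subsequence, for some $\delta>0$. We assume this in the whole section, with $\delta$ small.

\paragraph{Choice of the scales.}
By Corollary~\ref{cor}, $\int_0^{T+\delta}D^n\leq C$. By~\eqref{mass}, along a subsequence, $u^n_t\to\mu_t$ for $W_1$, uniformly on $[0,T+\delta]$. The limit coincides with the given solution up to time $T$. Moreover, $W_1(\mu_s,\mu_t)=o(|t-s|^{1/2})$, because $\sqrt{D^n}$ converges weakly in $L^2$ along a subsequence.

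Let $x_0$ be a simple blow-up point, and set once and for all
$$
\kappa=\frac1{100},\qquad a=\frac\kappa6 .
$$
Since $\int_0^TD<\infty$, Lemma~\ref{neg}-(ii) with $q=1/\kappa$ shows that $u_T^{-2q}$ is locally integrable. By H\"older's inequality,
\begin{equation}\label{low}
\int_{B_R(x_0)}u_T\geq cR^{2+\kappa}\qquad\hbox{for } R\leq1 .
\end{equation}
Let $\mu^R$ be the zoom of $\mu$ at $(T,x_0)$ with factor $R$, and let $\xi^R(t)$ be the barycenter of $\zeta\mu^R_t$. We define
\begin{gather*}
e(R)=\sup_{|t|\leq1}\Big(\big|\langle\mu^R_t,\zeta\rangle-8\pi\big|+\langle\mu^R_t,\zeta|x-\xi^R(t)|^2\rangle\Big),\\
Y(R)=\sup_{|t|\leq1}|\xi^R(t)|,\qquad X(R)=e(R)^{1-\kappa}+Y(R)^2 .
\end{gather*}
As $R\to0$, we have $X(R)\to0$, while $X(R)/R^{2-\kappa}\to\infty$ by~\eqref{low}. Fix a small dyadic $R_0$. Considering the successive records of this ratio, we find dyadic numbers $R_j\to0$ such that, with $X=X(R_j)$,
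\begin{equation}\label{doub}
R_j^{2-\kappa}\leq X\qquad\hbox{and}\qquad X(KR_j)\leq K^{2-\kappa}X\quad\hbox{for all dyadic }K\in[1,R_0/R_j].
\end{equation}
We will show that $X(R_j)=o(X)$ as $j\to\infty$, which is absurd.

\paragraph{Notation for the rest of the section.}
Choose $n_j$ such that $\sup_tW_1(u^{n_j}_t,\mu_t)\leq R_j^{10}$; this error is negligible in all that follows. We now denote by $(u,v)$ the zoom of $(u^{n_j},v^{n_j})$ at $(T,x_0)$ with factor $R=R_j$. We drop the index $j$, and all limits are as $j\to\infty$. We set
$$
\e=X^{1/(1-\kappa)},\qquad\hbox{so that}\qquad\sqrt X=\e^{1/2-3a}.
$$
We write $g=\theta\partial_tv+g_0$, where $\|g_0\|_4\leq CR^{3/2}\leq CX^{3/4}$. We denote by $\xi(t)$ the barycenter of $\zeta u_t$. By~\eqref{doub} and Lemma~\ref{reg}, for each fixed $K$ and all $|t|\leq K^2$,
\begin{equation}\label{var}
\Big|\int\zeta u_t-8\pi\Big|+\int_{B_K}|x-\xi(t)|^2u_t+\sup_{1/K\leq|x|\leq K}u_t\leq C_K\e,\qquad|\xi(t)|\leq C_K\sqrt X .
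\end{equation}
Also $|\xi(0)|\leq C\e$, since $\mu^R_0$ has an atom of mass $8\pi$ at the origin.

For fixed dyadic $K$, the scale $KR$ satisfies~\eqref{doub} with the same $X$, up to a constant factor. The lemmas below are proved at unit scale, and therefore also hold at the scale $K$, with constants depending on $K$.

\vip
We first compare $v$ to the potential $V_*(x)=-4\log|x|$ of $8\pi\delta_0$. Let $\mathcal A=\{\frac12\leq|x|\leq3\}$.

\begin{lemma}\label{field}
After subtracting a constant from $v$, we have, for all $|t|\leq4$,
$$
\|v_t-V_*\|_{L^1(B_3)}+\|v_t-V_*\|_{W^{1,\infty}(\mathcal A)}\leq C\sqrt X .
$$
\end{lemma}

\begin{proof}
By~\eqref{duh}, on $B_3$, $\nabla(v_t-V_*)$ equals the time integral of $\nabla\Kk_s*(u_{t-s}-8\pi\delta_0)$, up to an error $O(R)$. Let
$$
w_t=\int_0^1\Kk_s*\big(\zeta(\cdot/8)u_{t-s}-8\pi\delta_0\big)\dd s .
$$
By~\eqref{var} and since $\|\nabla\Kk_s\|_1\leq Cs^{-1/2}$, its norms in $L^1(B_3)$ and $W^{1,\infty}(\mathcal A)$ are at most $C\sqrt X$.

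We split the rest of the source according to its dyadic parabolic distance $K$ from the origin. By~\eqref{doub}, if $\varphi$ is supported in $B_K$, $|s|\leq K^2$ and $K\leq R_0/R$,
$$
\Big|\int\varphi u_s-8\pi\varphi(0)\Big|\leq C\big(\|\varphi\|_\infty+K\|\nabla\varphi\|_\infty\big)K^{1-\kappa/2}\sqrt X .
$$
The piece at distance $K$ thus contributes at most $CK^{-\kappa/2}\sqrt X$ to the gradient on $B_3$. The pieces at distance larger than $cR_0/R$ contribute $O(R)$ in total. Hence $|\nabla(v_t-V_*-w_t)|\leq C\sqrt X$ on $B_3$.

This proves the claim up to a function of time. Testing the equation for $v$ against a smooth probability density supported in $\mathcal A$ shows that this function can be chosen with derivative $O(\sqrt X)$.
\end{proof}

We introduce a local free energy and a maximal function:
$$
\Ff(u,v)=\int\zeta\Big(u\log u-u-uv+\frac12|\nabla v|^2\Big)+\int v\,\nabla V_*\cdot\nabla\zeta,\qquad
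\Dd(t)=X+\sup_{0<\sigma\leq\sqrt X}\frac1\sigma\int_{t-\sigma}^tD_{B_1}.
$$
The next lemma describes the solution at the times where $\Dd$ is not too large. It requires no lower bound on the width of the bubble.

\begin{lemma}\label{static}
There is a constant $F_*$ with the following property. Let $|t|\leq3$ satisfy $\Dd=\Dd(t)\leq(\log X)^2$. There are $\ell,z$, with $\ell+|z-\xi(t)|\leq C\sqrt\e$, such that, setting $U=U_{\ell,z}$, $V=V_{\ell,z}$ and $\omega=(\ell^2+|x-z|^2)^{1/2}$,
\begin{gather*}
u_t\leq C\omega^{-2}\hbox{ on }B_2,\qquad\|u_t-U\|_{L^1(B_2)}\leq C\sqrt{X\Dd},\\
\|v_t-V\|^2_{H^1(B_2)}+|\Ff(u_t,v_t)-F_*|\leq CX^{1/3}\Dd^{2/3}.
\end{gather*}
\end{lemma}

\begin{proof}
We omit $t$. Note that $\|g\|^2_{L^2(B_1)}+\int_{B_1}u|\nabla h|^2\leq C\Dd$.

\vip
{\it Step 1.} Let $B_{\ell_0}(z_0)$ have minimal radius among the balls centered in $\overline{B_1}$ that carry a mass $m_0/4$. By~\eqref{var}, $\ell_0+|z_0-\xi|\leq C\sqrt\e$, so that $\ell_0^2\Dd\to0$. By Lemma~\ref{lim}, the zoom at $(t,z_0)$ with factor $\ell_0$ converges to a bubble. By the choice of the ball, this is $U_{\ell_*,0}$, where $\ell_*$ depends only on $m_0$.

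So for some constant $K$, the ball $B_{K\ell_0}(z_0)$ has mass at least $8\pi-m_0/4$, and the rest of $B_4$ has mass at most $m_0/2$. Lemma~\ref{reg} now gives
\begin{equation}\label{pw}
u\leq C(\ell_0+|x-z_0|)^{-2}\quad\hbox{and}\quad|\nabla v|\leq C(\ell_0+|x-z_0|)^{-1}\quad\hbox{on }B_2 .
\end{equation}
Its hypothesis follows from~\eqref{mass} when $|x-z_0|\leq X^{1/4}$, and from~\eqref{var} otherwise. In particular $\int_{B_1}|\nabla v|^2\leq C|\log\ell_0|$.

\vip
{\it Step 2.} Put $\delta=\sqrt{\Dd|\log\ell_0|}\leq C|\log\ell_0|^{3/2}$. The Schwarzian derivative of $V_*$ vanishes outside the origin. Hence on $\mathcal A$,
$$
S=\partial(\partial v-\partial V_*)-\tfrac12\big((\partial v)^2-(\partial V_*)^2\big).
$$
By~\eqref{schw} and Lemma~\ref{field}, we can apply Lemma~\ref{cplx}-(i) to $\zeta(2\cdot)S$, and we get $[\zeta(2\cdot)S]\leq C\delta$.

Let $r_i=2^i\ell_0\leq\frac18$ and let $M_i$ be the supremum of $\psi$ on $B_{r_i}(z_0)$. By~\eqref{pw}, $M_{i+1}\leq CM_i$. Lemma~\ref{cplx}-(ii) provides $P_i\in\mathcal P$ such that $|\psi-P_i|\leq C\delta r_iM_i$ on $B_{r_i}(z_0)$. By Step 1 and since $\delta\ell_0\to0$, the polynomial $P_0$ is a positive multiple of $\ell^2+|x-z|^2$, with $\ell\asymp\ell_0$ and $|z-z_0|\leq C\ell_0$. This defines $\ell$ and $z$.

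The supremum of an element of $\mathcal P$ on a ball is multiplied by at most $C4^n$ when the radius is multiplied by $2^n$. Summing the differences $P_{n+1}-P_n$, we find
$$
|\psi-P_0|\leq C\sum_{n\leq i}4^{i-n}\delta r_nM_n\qquad\hbox{on }B_{r_i}(z_0).
$$
By induction, $M_i\leq C4^iM_0$ as long as $\delta r_i\leq c$, for a small constant $c$. It follows that for some constant $c_1$,
\begin{equation}\label{vV}
|v-V-c_1|\leq C\delta\omega\qquad\hbox{where }\omega\leq c\min\{1,\delta^{-1}\}.
\end{equation}

{\it Step 3.} Let $r_*=(\e/\Dd)^{1/4}$. Then $r_*\to0$, $r_*^2\Dd\to0$ and $r_*\geq\e^{1/3}\gg\ell$. Changing $r_*$ by a factor at most $2$, we may assume that $r_*/\ell$ is a power of $2$. Let $\bar v(r)$ be the mean of $v$ on $\partial B_r(z)$. For $C\ell\leq r\leq r_*$,
$$
-r\bar v'(r)=\frac1{2\pi}\int_{B_r(z)}(u-g)\geq3 .
$$
Cut $B_{r_*}(z)$ into $A_0=B_\ell(z)$ and dyadic annuli $A_1,A_2,\dots$ By~\eqref{pw}, $e^v$ is comparable on $A_i$ to a constant $w_i$, and we have shown that $w_i\leq C8^{n-i}w_n$ for $n\leq i$.

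Let $f=e^{h/2}$ and let $\bar f$ be its mean on $A_0$. By the Poincar\'e inequality, the mean of $(f-\bar f)^2$ on $A_i$ is at most $C\sum_{n\leq i}2^{i-n}\int_{A_n}|\nabla f|^2$. We multiply by $w_i$ and sum over $i$. With $\tilde U=\bar f^2e^v$ and $\varrho=\sqrt u-\sqrt{\tilde U}$, this gives
\begin{equation}\label{hardy}
\int_{B_{r_*}(z)}\varrho^2\omega^{-2}\leq C\int_{B_{r_*}(z)}e^v|\nabla f|^2\leq C\Dd .
\end{equation}
By~\eqref{vV}, $\tilde U=\gamma U(1+O(\delta\omega))$ in the region where~\eqref{vV} holds, for some constant $\gamma$. To identify $\gamma$, we test $-\Delta(v-V)=u-U-g$ against $\varphi=\zeta((\cdot-z)/\ell)$. We get $\int\varphi(u-U)=O(\delta\ell)$, while $\int\varphi|u-\tilde U|=O(\delta\ell)$ by~\eqref{hardy}. Thus $\gamma=1+O(\delta\ell)$. Using the decay of $w_i$ in the region $\omega\geq c/\delta$, we conclude that
$$
|\tilde U-U|\leq C\delta\omega U\qquad\hbox{on all of }B_{r_*}(z).
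$$
On this ball, $|u-U|\leq\varrho^2+2|\varrho|\sqrt{\tilde U}+C\delta\omega U$. By~\eqref{hardy}, the integrals of these three terms against $\omega^{-3a}$ are at most $C\Dd r_*^{2-3a}$, $C\sqrt\Dd\,\ell^{1-3a}$ and $C\delta\ell^{1-3a}$. Outside this ball, the integral of $(u+U)\omega^{-3a}$ is at most $C\e r_*^{-2-3a}$, by~\eqref{var}. Altogether,
$$
I:=\int_{B_2}|u-U|\,\omega^{-3a}\leq C\e^{1/2-2a}\sqrt\Dd,\qquad\hbox{whence}\qquad I^{1-a}\leq C\sqrt{X\Dd}.
$$
This proves the $L^1$ bound. Since $|u-U|\leq C\omega^{-2}$, it also gives $\|u-U\|_{L^{1+a}(B_2)}\leq C\sqrt{X\Dd}$.

\vip
{\it Step 4.} Let $\phi=v-V$ and $N=\|\phi\|_{H^1(B_2)}$. As $|z|+\ell\leq C\sqrt X$, $\phi$ satisfies the bounds of Lemma~\ref{field}. We multiply $-\Delta\phi=u-U-g$ by $\phi$ and integrate on $B_1$. By the Sobolev embedding and Nash's inequality $\|\phi\|^2_{L^2}\leq C\|\phi\|_{L^1}N$,
$$
N^2\leq CX+CN\sqrt{X\Dd}+C\sqrt\Dd\,X^{1/4}N^{1/2}.
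$$
Hence $N^2\leq CX^{1/3}\Dd^{2/3}$. Next, with $\Psi(s)=s\log s-s-sV$, an integration by parts gives
$$
\Ff(u,v)-\Ff(U,V)=\int\zeta\big(\Psi(u)-\Psi(U)\big)-\int\zeta(u-U)\phi+\frac12\int\zeta|\nabla\phi|^2+\int\phi\,\nabla(V_*-V)\cdot\nabla\zeta .
$$
The last three terms are $O(X^{1/3}\Dd^{2/3})$. We have $\Psi(s)=s\log(s\omega^2)+s(2\log\omega-1)$, and $u\omega^2$, $U\omega^2$ are bounded. Therefore
$$
|\Psi(u)-\Psi(U)|\leq C|u-U|^{1-a}\omega^{-2a}+C|u-U|\omega^{-a}.
$$
By H\"older's inequality, the first term is thus $O(I^{1-a})$, and $\sqrt{X\Dd}\leq X^{1/3}\Dd^{2/3}$.

Finally, if $\dot U,\dot V$ denote derivatives with respect to $\ell$ or $z$, the corresponding derivative of $\Ff(U,V)$ is
$$
-\log(8\ell^2)\int(1-\zeta)\dot U+\int\dot V\,\nabla(V_*-V)\cdot\nabla\zeta .
$$
This is $O(\ell|\log\ell|)$ for $\ell$, and $O(\ell^2|\log\ell|+|z|)$ for $z$. So there is a constant $F_*$ such that $\Ff(U,V)=F_*+O(\ell^2|\log\ell|+|z|^2)=F_*+O(X)$.
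\end{proof}

We deduce that the local dissipation is small and that the bubble hardly moves.

\begin{lemma}\label{diss}
It holds that $\int_{-2}^2D_{B_1}\leq CX$ and $Y(R)=o(\sqrt X)$.
\end{lemma}

\begin{proof}
{\it Step 1.} A direct computation gives
$$
\frac{\dd}{\dd t}\Ff(u_t,v_t)=-\int\zeta u|\nabla h|^2-\int\zeta g\,\partial_tv-\int uh\nabla h\cdot\nabla\zeta-\int\partial_tv\,\nabla(v-V_*)\cdot\nabla\zeta .
$$
We have $|\nabla\zeta|^2\leq C\zeta$, and $\int_{\mathcal A}uh^2\leq C\e(\log\e)^2\leq CX$. With Lemma~\ref{field}, we get
$$
\frac{\dd}{\dd t}\Ff(u_t,v_t)\leq-\frac12D_{B_1}+CX .
$$
Let $\sigma_i=3-2^{-i}$ and $d_i=1+X^{-1}\int_{-\sigma_i}^{\sigma_i}D_{B_1}$. We know that $d_i\leq C/X$. Let $J$ be the least integer such that $(2/3)^J|\log X|\leq1$, so that $2^J=o((\log X)^2)$.

For $i<J$, the weak maximal inequality provides $t_+\in[\sigma_i,\sigma_{i+1}]$ and $t_-\in[-\sigma_{i+1},-\sigma_i]$ such that $\Dd(t_\pm)\leq C2^iXd_{i+1}\leq(\log X)^2$. We integrate between these two times and use Lemma~\ref{static}. This gives $d_i\leq C2^id_{i+1}^{2/3}$, whence
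$$
\log d_0\leq C\sum_{i\geq0}(i+1)(2/3)^i+(2/3)^J\log(C/X)\leq C .
$$

{\it Step 2.} By Step 1 at a larger scale, $\int_{-2}^2D_{B_2}\leq CX$. Also, $|\xi'|\leq C\sqrt{D_{B_2}}$.

Fix $\eta>0$. Using a logarithmic cutoff, we find $\varphi\in C_c^\infty(B_1)$, equal to $x_1$ near $0$, such that $\|\varphi\|_{H^2}\leq\eta$. By~\eqref{var},
$$
8\pi\xi_1(t)=\int\varphi u_t+o(\sqrt X)=\int\varphi g_t-\int v_t\Delta\varphi+o(\sqrt X).
$$
We have $\|v_t-v_s\|_{L^2(B_1)}\leq C\sqrt X$. Hence $|\xi_1(t)-\xi_1(s)|\leq C\sqrt{\eta X}+o(\sqrt X)$ for all $s,t\in[-1,1]$ at which $\|g\|^2_{L^2(B_1)}\leq X/\eta$. Every time in $[-1,1]$ is within $C\eta$ of such a time, so the same bound holds for all $s,t\in[-1,1]$. The same is true of $\xi_2$. Since $\eta$ is arbitrary and $|\xi(0)|\leq C\e$, the conclusion follows.
\end{proof}

We can now linearize around the Dirac mass. For a radial test function $\varphi$, we set
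$$
\langle\nu_t,\varphi\rangle=\frac1\e\Big(\int\varphi(x-\xi(t))u_t(x)\dd x-8\pi\varphi(0)\Big),\qquad L\varphi=\partial_r^2\varphi-\frac3r\partial_r\varphi .
$$

\begin{lemma}\label{lin}
For any radial $\varphi\in C_c^\infty(\R^2)$, uniformly for $t_1,t_2$ in a bounded interval,
$$
\langle\nu_{t_2},\varphi\rangle-\langle\nu_{t_1},\varphi\rangle=\int_{t_1}^{t_2}\langle\nu_t,L\varphi\rangle\dd t+o(1).
$$
\end{lemma}

\begin{proof}
A change of scale moves $\xi$ by $O(\e)$, hence changes $\langle\nu_t,\varphi\rangle$ by $o(1)$. We may thus assume that $\varphi$ is supported in $B_{1/2}$ and that $t_1,t_2\in[-1,1]$. We write $\nabla\varphi(x)=\beta(x)x$, with $\beta$ smooth and radial.

Let $\Ee=X+D_{B_2}$, so that $\int_{-1}^1\Ee\leq CX$. A time $t\in[-1,1]$ is \emph{good} if $\Dd(t)\leq\sqrt X$. By Lemma~\ref{diss}, the other times form a set of measure at most $C\sqrt X$. The integral of $\sqrt\Ee$ over this set is at most $CX^{3/4}$.

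\vip
{\it Step 1.} At a good time, with the notation of Lemma~\ref{static}, we have $\|u-U\|_{L^1(B_2)}\leq CX^{3/4}$ and $\int_{B_2}u\omega^2\leq C\e$. Integrating $U|x-z|^2$ on $B_{K\ell}(z)$, we deduce that $\ell^2\log K\leq C\e+o(\e)$ for each fixed $K$. So $\ell^2=o(\e)$.

Since $\int_{B_2}U\omega^2\leq C\e|\log\e|$ and $|u-U|\leq C\omega^{-2}$, H\"older's inequality also gives
\begin{equation}\label{good}
\|\omega(u-U)\|_{L^{1+a}(B_2)}\leq C\e^{3/4}.
\end{equation}
We define, at all times,
$$
\tilde\ell(t)=\e+\frac1{4\pi^2}\int\zeta u_t|x-\xi(t)| .
$$
As $\int U|x-z|=4\pi^2\ell$, \eqref{good} shows that $|\ell-\tilde\ell|+|z-\xi|\leq C\e^{3/4}$ at good times. At all times, $|\tilde\ell'|+|\xi'|\leq C\sqrt\Ee$. Consequently, $\tilde\ell^2=o(\e)$ uniformly on $[-1,1]$.

\vip
{\it Step 2.} By the definition of $\xi$ and~\eqref{var}, $\int u\nabla\varphi(\cdot-\xi)=O(\e)$. Hence
$$
\e\frac{\dd}{\dd t}\langle\nu_t,\varphi\rangle=-\int u\nabla h\cdot\nabla\varphi(\cdot-\xi)+O(\e\sqrt\Ee).
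$$
This is always $O(\sqrt{\e\Ee})$. At a good time, we replace $\xi$ by $z$ on the right, at a cost $O(\e^{3/4}\sqrt\Ee)$, and we take $z$ as the origin.

Let $w=v-\Gamma*(\zeta u)$. Where $\zeta=1$, we have $\Delta w=g$. By Lemma~\ref{field} and~\eqref{var}, $\|w\|_{L^1}\leq C\sqrt X$ there. So the $H^2$ norm of $w$ on a neighborhood of the support of $\varphi$ is at most $C\sqrt\Ee$. By symmetrization,
$$
-\int u\nabla h\cdot\nabla\varphi=\int u\Delta\varphi-\frac1{4\pi}\iint H(x,y)(\zeta u)(x)(\zeta u)(y)\dd x\dd y+\int u\nabla\varphi\cdot\nabla w,
$$
where
$$
H(x,y)=\frac{(x-y)\cdot(\beta(x)x-\beta(y)y)}{|x-y|^2}=\beta(x)+\beta(y)-\beta(0)+O(|x||y|).
$$
To check this expansion, assume that $|y|\leq|x|$ and use $|\beta(x)-\beta(y)|\leq C|x||x-y|$. The remainder contributes $o(\e)$, by Step 1. We have $\int\zeta u=8\pi+O(\e)$, $\int\beta u=8\pi\beta(0)+O(\e)$ and $\Delta\varphi(0)=2\beta(0)$. The first two terms therefore add up to
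$$
\langle u-8\pi\delta_0,\Delta\varphi-4\beta\rangle+o(\e)=\e\langle\nu_t,L\varphi\rangle+o(\e).
$$

In the third term we replace $u$ by $U$, at a cost $O(\e^{3/4}\sqrt\Ee)$ by~\eqref{good}. The field $U\nabla\varphi$ is radial, so it equals $-\nabla\Theta_0$ for some compactly supported $\Theta_0$, and $\int U\nabla\varphi\cdot\nabla w=\int\Theta_0g$. Put
$$
\Theta_{\ell,z}(x)=\frac{\ell^2}{\ell^2+|x-z|^2}.
$$
Integrating in the radial variable, we find $\|\Theta_0-4\beta(0)\zeta\Theta_{\ell,z}\|_2\leq C\ell^2$. The derivatives of $\Theta_{\ell,z}$ in $(\ell,z)$ are bounded by $C\ell/\omega^2$, hence are bounded in $L^2$. Setting $\Theta=\Theta_{\tilde\ell,\xi}$, we conclude that at good times,
$$
\e\frac{\dd}{\dd t}\langle\nu_t,\varphi\rangle=\e\langle\nu_t,L\varphi\rangle+4\theta\beta(0)\int\zeta\Theta\,\partial_tv+o(\e)+O(\e^{3/4}\sqrt\Ee).
$$
At the other times, the left-hand side and the first two terms on the right are $O(\sqrt{\e\Ee})$. Since $\sqrt\e X^{3/4}+\e^{3/4}\sqrt X=o(\e)$, it only remains to prove that
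\begin{equation}\label{mem}
\int_{t_1}^{t_2}\int\zeta\Theta\,\partial_tv=o(\e).
\end{equation}

{\it Step 3.} We write $v=\tilde V+\phi$, where $\tilde V=V_{\tilde\ell,\xi}$. We have $\int\Theta_{\ell,z}\partial_\ell V_{\ell,z}=-4\pi\ell$ and $\int\Theta_{\ell,z}\nabla_zV_{\ell,z}=0$. Thus
$$
\int\zeta\Theta\,\partial_t\tilde V=-2\pi(\tilde\ell^2)'+O(\e\sqrt\Ee),
$$
whose time integral is $o(\e)$ by Step 1.

The derivatives of $V_{\ell,z}$ in $(\ell,z)$ have norm at most $C|\log\ell|^{1/2}$ in $L^2(B_2)$, and $\tilde\ell\geq\e$. At a good time, Lemma~\ref{static} and Step 1 thus give $\phi=\phi_1+\phi_2$, with
$$
\|\phi_1\|_{H^1(B_2)}\leq CX^{1/3},\qquad\|\phi_2\|_{L^2(B_2)}\leq C\e^{2/3}.
$$
The same is true at all times. Indeed, every time is within $C\sqrt X$ of a good one, and $\|\partial_t\phi\|_{L^2(B_2)}\leq C\sqrt{\Ee|\log\e|}$.

The function $k=\tilde\ell/(\tilde\ell^2+|x-\xi|^2)$ satisfies $\|k\|_2\leq C$ and $\|k\|_{1+a}\leq C\tilde\ell^{1-2a}$. Hence $\int\zeta k|\phi|\leq C\e^{2/3}$. Since $\Theta=\tilde\ell k$ and $|\partial_t\Theta|\leq Ck\sqrt\Ee$, an integration by parts in time yields
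$$
\Big|\int_{t_1}^{t_2}\int\zeta\Theta\,\partial_t\phi\Big|\leq C\e^{2/3}(\sqrt\e+\sqrt X)=o(\e).
$$
This proves~\eqref{mem}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stab}]
By~\eqref{doub}, if $\varphi$ is radial and supported in $B_K$, and $|t|\leq K^2$, then
$$
\limsup_j|\langle\nu_t,\varphi\rangle|\leq CK^5\|\varphi\|_{C^2}.
$$
By Lemma~\ref{lin}, along a subsequence, $\langle\nu_t,\varphi\rangle$ converges for each radial $\varphi\in C_c^\infty$, locally uniformly in $t\in\R$. We still denote the limit by $\nu$. It grows at most polynomially in space and time, and $\frac{\dd}{\dd t}\langle\nu_t,\varphi\rangle=\langle\nu_t,L\varphi\rangle$. It has two positivity properties:

\vip
\noindent $\bullet$ $\langle\nu_t,\varphi\rangle\geq0$ for all $t$, if $\varphi\geq0$ and $\varphi(0)=0$;

\vip
\noindent $\bullet$ $\langle\nu_0,\varphi\rangle\geq0$ for all $\varphi\geq0$, because $\mu^R_0\geq8\pi\delta_0$ and $|\xi(0)|\leq C\e$.

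\vip
For $b>0$, let $f(t,b)=\langle\nu_t,e^{-b|x|^2}\rangle$. Then $\partial_bf\leq0$. Since $Le^{-b|x|^2}=(4b+4b^2|x|^2)e^{-b|x|^2}$,
$$
\partial_tf=4bf-4b^2\partial_bf\geq4bf .
$$
If $f(0,b)>0$, then $f(t,b)$ grows exponentially in $t$, which is impossible. Hence $f(0,\cdot)=0$. Along the characteristics $b'=4b^2$, we deduce that $f(t,b)=0$ whenever $1/b+4t>0$. As $f(t,\cdot)$ is analytic, $f$ vanishes identically.

Any radial $\varphi\in C_c^\infty$ differs from $\varphi(0)e^{-|x|^2}$ by at most $C|x|^2e^{-|x|^2}$. The first positivity property then shows that $\nu=0$. Taking $\varphi=\zeta$ and $\varphi=|x|^2\zeta(x/3)$, we obtain $e(R_j)=o(\e)$. Together with Lemma~\ref{diss}, this gives
$$
X=e(R_j)^{1-\kappa}+Y(R_j)^2=o(X),
$$
which is the desired contradiction.
\end{proof}

\section{From stability to multiple collapses}\label{smu}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $m$ such that $8\pi k<m<\min\{\chi,8\pi(k+1)\}$. Let $e_j=e^{2i\pi j/k}$ and $\gamma(x)=\pi^{-1}e^{-|x|^2}$, and let $G$ be the Green function of $1-\Delta$. For $\sigma\in[0,1]$ and a small $\eta>0$, we consider the datum
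$$
u^\sigma_0=(\chi-m)\gamma+\frac mk\sum_{j=1}^k\eta^{-2}\gamma\Big(\frac{\cdot-\sigma e_j}\eta\Big),\qquad v^\sigma_0=G*u^\sigma_0 .
$$
It depends continuously on $\sigma$. By uniqueness, the solution is invariant under the rotation of angle $2\pi/k$, and it is radial if $\sigma=0$.

\vip
{\it Step 1.} These data satisfy~\eqref{H} with $b=1$, and with $A$ independent of $\sigma$ and $\eta$. The quantity $M_2(0)$ is bounded. Since $\|v^\sigma_0\|^2_{H^1}=\int u^\sigma_0v^\sigma_0$,
$$
F(0)\leq\int u^\sigma_0\log u^\sigma_0-\frac12\int u^\sigma_0\,G*u^\sigma_0+C\leq2m\Big(1-\frac m{8\pi k}\Big)|\log\eta|+C .
$$
This tends to $-\infty$ as $\eta\to0$. By Proposition~\ref{expl} with $t_1=0$, the maximal time $T(\sigma)$ and the integral $\int_0^{T(\sigma)}\sqrt D$ tend to $0$, uniformly in $\sigma$.

Let $\mu^\sigma$ be the final measure given by Theorem~\ref{quant}. By~\eqref{mass}, as $\eta\to0$ and uniformly in $\sigma$,
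$$
W_1\Big(\mu^\sigma,\ (\chi-m)\gamma+\frac mk\sum_{j=1}^k\delta_{\sigma e_j}\Big)\to0 .
$$
The measure $\mu^\sigma$ has at most $\chi/(8\pi)$ atoms. Testing against $(1-{\rm dist}(x,\Bb)/r)_+$, we see that their total mass is at most $m+Cr^2+o(1)/r$. We can thus fix $\eta$ so small that $\sum_{x\in\Bb}k_x\leq k$ for all $\sigma$, and that $\mu^1$ has no atom at the origin. If $k=1$, the datum with $\sigma=0$ proves the theorem. From now on, $k\geq2$.

\vip
{\it Step 2.} If $\Bb$ contains a point other than $0$, it contains its $k$ rotations. These are then the only blow-up points, and they are simple.

Assume next that $\Bb=\{0\}$ and $k_0\geq2$. Two separated bubbles cannot both satisfy $|z_n|=O(\ell_n)$. So by Theorem~\ref{quant}, along a subsequence, there is a bubble $(\ell_n,z_n)$ with $z_n\to0$ and $\ell_n=o(|z_n|)$. Its $k$ rotations are pairwise separated bubbles. Hence $k_0\geq k$, and so $k_0=k$. These $k$ bubbles account for the whole mass of the atom. Since $u_t\to u_T$ in $L^1$ outside any neighborhood of $0$, the decomposition stated in Theorem~\ref{main} holds.

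Thus $[0,1]$ is the disjoint union of the three sets
\begin{align*}
\Sigma_1&=\{\sigma:\Bb=\{0\}\hbox{ and }k_0=1\},\\
\Sigma_2&=\{\sigma:\Bb\hbox{ consists of $k$ simple points other than }0\},\\
\Sigma_3&=\{\sigma:\Bb=\{0\}\hbox{ and }k_0=k\},
\end{align*}
and it suffices to show that $\Sigma_3$ is not empty.

\vip
{\it Step 3.} Assume that $\Sigma_3=\emptyset$. Then $1\in\Sigma_2$ by Step 1. Also $0\in\Sigma_1$, because $\Bb$ is then finite and invariant under all rotations. Every solution of the family has a simple blow-up point. By Theorem~\ref{stab}, $\sigma\mapsto\mu^\sigma$ is therefore weakly continuous on $[0,1]$.

A weak limit of measures having a mass $8\pi$ at the origin has an atom at the origin. So $\Sigma_1$ is closed. If $\sigma_n\in\Sigma_2$ tends to $\sigma$, then by tightness the $k$ atoms of $\mu^{\sigma_n}$ converge along a subsequence. The atoms of $\mu^\sigma$ thus have total mass at least $8\pi k$, and $\sigma\notin\Sigma_1$. So $\Sigma_2$ is closed as well. This contradicts the connectedness of $[0,1]$.
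\end{proof}

\appendix
\section{Technical lemmas}\label{app}

We first give the two facts used with the Schwarzian derivative.

\begin{lemma}\label{cplx}
(i) If $S\in L^1(\R^2)+L^2(\R^2)$ and $\bar\partial S=\partial f_1+f_2$, then $[S]\leq C(\|f_1\|_2+\|f_2\|_1)$.

(ii) If $\psi$ is real and of class $C^2$ on $\overline{B_{2r}}$, there is $P\in\mathcal P$ such that $\sup_{B_r}|\psi-P|\leq C\int_{B_{2r}}|\partial^2\psi|$.
\end{lemma}

\begin{proof}
(i) Let $\tilde S$ be the sum of the Beurling transform of $f_1$ and of the Cauchy transform of $f_2$. The former is an isometry of $L^2$, and $[1/|x|]<\infty$, so that $\tilde S$ satisfies the announced bound. The function $S-\tilde S$ is entire and its means on large discs tend to $0$. Hence it vanishes.

(ii) We may assume that $r=1$, and we set $\eta=\int_{B_2}|\partial^2\psi|$. The operator $\partial^2$ has the bounded fundamental solution $x/(\pi\bar x)$. Its convolution $\phi$ with ${\bf 1}_{B_2}\partial^2\psi$ thus satisfies $|\phi|\leq\eta$. Write $\psi-\phi=H_1+iH_2$, with $H_1,H_2$ real. In $B_2$ we have $\partial^2(H_1+iH_2)=0$, so that $H_2$ is biharmonic. Since $|H_2|\leq\eta$, its derivatives up to order $3$ are $O(\eta)$ on $B_1$.

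Hence $\partial^2H_1=-i\partial^2H_2$, its conjugate $\bar\partial^2H_1$, and their gradients are $O(\eta)$ on $B_1$. Each third derivative $\partial^n\bar\partial^{3-n}H_1$ contains $\partial^2$ or $\bar\partial^2$, and so is $O(\eta)$. We take for $P$ the Taylor polynomial of order $2$ of $H_1$ at $0$, without its terms in $x^2$ and $\bar x^2$.
\end{proof}

We next localize the logarithmic Hardy-Littlewood-Sobolev inequality. It states, see Carlen-Loss~\cite{CaL}, that for $f\geq0$ of mass $m$,
$$
\iint f(x)f(y)\log\frac1{|x-y|}\dd x\dd y\leq\frac m2\int f\log f+\frac{m^2}2(1+\log\pi-\log m).
$$

\begin{lemma}\label{hls}
Assume~\eqref{H} and let $t<T\wedge1$, $r\in(0,1]$ and $m\in[\pi,9\pi]$. If every ball of radius $r$ has mass at most $m$ for $u_t$, then
$$
F(t)\geq\Big(\frac12-\frac m{16\pi}\Big)\|\nabla v_t\|_2^2-C\big(1+M_2(t)+|\log r|\big).
$$
\end{lemma}

\begin{proof}
We apply the above inequality to $u{\bf 1}_{B_r(z)}$, integrate in $z$ and divide by $|B_r|$. With $w(x)=|B_r\cap B_r(x)|/|B_r|$, this gives
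$$
\iint w(x-y)\log\frac1{|x-y|}\,u(x)u(y)\dd x\dd y\leq\frac m2\int u\log_+u+C .
$$
The function $w$ is supported in $B_{2r}$ and satisfies $1-|x|/r\leq w\leq1$. The Green function of $1-\Delta$ therefore satisfies $G(x)\leq\frac1{2\pi}w(x)\log\frac1{|x|}+C(1+|\log r|)$. Hence
$$
\int uv\leq\frac{4\pi}m\int u\,G*u+\frac m{16\pi}\|v\|^2_{H^1}\leq\int u\log_+u+\frac m{16\pi}\|v\|_{H^1}^2+C(1+|\log r|).
$$
We conclude by using~\eqref{vb} and the bound $u\log(1/u)\leq|x|^2u+e^{-|x|^2}$.
\end{proof}

\end{document}
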